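\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{rem}[lem]{Remark}
\newtheorem{theorom}{Theorem}
\newtheorem{remrom}[theorom]{Remark}
\renewcommand{\thetheorom}{\Roman{theorom}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\om}{\Omega}
\newcommand{\Ha}{\mathcal{H}^{1}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\A}{\mathrm{A}}
\newcommand{\ed}{\mathrm{d}}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\scp}[2]{\langle#1,#2\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Rot}{Rot}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}

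\title[The Range of the div-curl-Product]{The Range of the div-curl-Product\\ and a Converse $\A_0^*$-$\A_1$-Lemma in the Hardy Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{42B30, 35F20, 35Q61, 58A10}

\begin{document}

\begin{abstract}
The scalar product of an irrotational and a solenoidal vector field lies in the Hardy space $\Ha$, and Coifman, Lions, Meyer and Semmes asked whether quantities of this kind fill that space. We construct a continuous function on $\R^3$, with compact support and mean zero, which is not a div-curl-product near the origin for any conjugate exponents $1<p,p'<\infty$. We also show that the products of square integrable fields miss part of $\Ha(\R^N)$ for every $N\geq3$. In the opposite direction, we prove surjectivity for all first order complexes satisfying an algebraic condition. Consequently, the products of one closed and one co-closed square integrable $q$-form fill $\Ha(\R^N)$ if and only if $2\leq q\leq N-2$.
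\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By the div-curl-lemma of Murat \cite{murat} and Tartar \cite{tartar}, the scalar product of an irrotational and a solenoidal field is weakly continuous. Coifman, Lions, Meyer and Semmes \cite{clms} found that the same cancellation restricts the functions which can occur as such products.

\begin{theorom}[Hardy space div-curl-lemma, \cite{clms}]
\label{I}
Let $N\geq2$, $1<p<\infty$ and $p'=p/(p-1)$. If $E\in L^p(\R^N)$ and $H\in L^{p'}(\R^N)$ satisfy $\curl E=0$ and $\dv H=0$, then $E\cdot H$ belongs to the real Hardy space $\Ha(\R^N)$, and $\|E\cdot H\|_{\Ha}\leq c\|E\|_p\|H\|_{p'}$.
\end{theorom}

They also expanded every element of $\Ha(\R^N)$ into an infinite series of compensated compactness quantities, and asked whether a single term is enough, see \cite[p.~258]{clms} and the account in \cite{lindberg2}. This is the question whether the div-curl-lemma has a converse.

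In three dimensions the converse fails locally, for continuous data, and for all exponents at once.

\begin{theorom}[no converse in 3D]
\label{II}
There is a continuous function $f:\R^3\to\R$ with compact support and $\int f=0$, so that $f\in\Ha(\R^3)$, with the following property. For no $1<p<\infty$ and no open neighbourhood $U$ of the origin are there $E\in L^p(U)$ and $H\in L^{p'}(U)$ with
$$\curl E=0,\qquad\dv H=0,\qquad E\cdot H=f\qquad\text{in }U.$$
\end{theorom}

This is sharp in two respects. Every H\"older continuous function on $\R^3$, and every square integrable function on $\R^N$ with $N\geq4$, is locally a div-curl-product with $p=2$, see Lemma \ref{sharp}. In higher dimensions there is a different obstruction, which concerns unbounded data.

\begin{theorom}[decay of non-negative products]
\label{III}
Let $N\geq2$, $1<p<\infty$, $p\neq N$, and $\alpha:=1-\min\{p/N,N/p\}$. If $E\in L^p(B_1)$ and $H\in L^{p'}(B_1)$ satisfy $\curl E=0$, $\dv H=0$ and $E\cdot H\geq0$ in the unit ball $B_1\subset\R^N$, then
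$$\forall\,0<r\leq\tfrac14\qquad\int_{B_r}E\cdot H\leq c\,r^{\alpha}\,\|E\|_{L^p(B_1)}\|H\|_{L^{p'}(B_1)}$$
with $c=c(N,p)$. In particular, the products in Theorem \ref{I} do not fill $\Ha(\R^N)$ if $p\neq N$.
\end{theorom}

Theorems \ref{II} and \ref{III} are proved in Section \ref{secneg}.

Pauly \cite{pauly} and Waurick \cite{waurick} showed that the div-curl-lemma is an instance of a statement on complexes, called the $\A_0^*$-$\A_1$-lemma in \cite{pauly}. In that setting we obtain a positive answer. Let $V_0,V_1,V_2$ be finite-dimensional real inner product spaces, and let
$$\A_0=\sum_{i=1}^NA_0^i\partial_i,\qquad\A_1=\sum_{i=1}^NA_1^i\partial_i,\qquad\A_1\A_0=0,$$
with linear maps $A_0^i:V_0\to V_1$ and $A_1^i:V_1\to V_2$. We write $\A_j^*$ for the formal adjoints and put $A_j(\xi):=\sum_i\xi_iA_j^i$. A vector $e\in V:=\sum_iA_0^iV_0$ is called \emph{regular} if
$$\forall\,\xi\in\R^N\setminus\{0\}\qquad A_1(\xi)e\neq0,$$
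that is, if it lies outside the wave cone of $\A_1$.

\begin{theorom}[converse $\A_0^*$-$\A_1$-lemma]
\label{IV}
Let $N\geq2$ and $1<p<\infty$, and let a regular vector exist. Then for every $f\in\Ha(\R^N)$ there are $E\in L^p(\R^N;V_1)$ and $H\in L^{p'}(\R^N;V_1)$ with
$$\A_1E=0,\qquad\A_0^*H=0,\qquad\scp{E}{H}=f,\qquad\|E\|_p\|H\|_{p'}\leq c\|f\|_{\Ha},$$
where $\scp{\cdot}{\cdot}$ is the pointwise inner product and $c$ does not depend on $f$.
\end{theorom}

See Theorem \ref{converse} for a version with control of the supports. In Section \ref{secapp} we apply these results to the de Rham complex and to the biharmonic complex. For $1\leq q\leq N-1$ let
$$\mathcal{P}_{q,p}(\R^N):=\big\{\scp{E}{H}\,:\,E\in L^p(\R^N;\Lambda^q),\ H\in L^{p'}(\R^N;\Lambda^q),\ \ed E=0,\ \delta H=0\big\}\subset\Ha(\R^N).$$
The div-curl-products form the set $\mathcal{P}_{1,p}$, and the Hodge star gives $\mathcal{P}_{q,p}=\mathcal{P}_{N-q,p'}$.

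\begin{theorom}[range of the $\delta$-$\ed$-product]
\label{V}
Let $N\geq2$, $1\leq q\leq N-1$ and $1<p<\infty$.
\begin{itemize}
\item[\bf(i)] If $2\leq q\leq N-2$, then $\mathcal{P}_{q,p}(\R^N)=\Ha(\R^N)$.
\item[\bf(ii)] If $N\leq3$ or $p\neq N$, then $\mathcal{P}_{1,p}(\R^N)=\mathcal{P}_{N-1,p'}(\R^N)\neq\Ha(\R^N)$.
\end{itemize}
In particular, $\mathcal{P}_{q,2}(\R^N)=\Ha(\R^N)$ if and only if $2\leq q\leq N-2$.
\end{theorom}

\begin{remrom}
The case $N=p=2$ of (ii) is due to Suragan \cite{suragan}, and it is the only place where we use a result of that paper. Theorem \ref{V} leaves one family of cases undecided, namely $\mathcal{P}_{1,N}(\R^N)=\mathcal{P}_{N-1,N'}(\R^N)$ for $N\geq4$.
\end{remrom}

Most earlier work on the question concerns the Jacobian, whose higher integrability was discovered by M\"uller \cite{mueller}. Lindberg \cite{lindberg1} proved by scaling that the Jacobian and several bilinear quantities are not onto $\Ha$ when they are defined on inhomogeneous Sobolev spaces. That argument does not apply to the scale invariant spaces of Theorem \ref{I}. Guerra, Koch and Lindberg \cite{gkl} showed that surjectivity is equivalent to an a priori estimate, and \cite{lindberg2} develops a Banach space approach for quadratic quantities.

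The closest result is the recent theorem of Suragan \cite[Theorem 1.1]{suragan}: for every $N\geq2$ there is a continuous function with compact support and mean zero which is not the Jacobian of any $W^{1,N}$-map near the origin. For $N=p=2$, Jacobians and div-curl-products are the same functions. For $N\geq3$, Jacobians are div-curl-products of a special form, and the question for general products remained. The proof in \cite{suragan} uses plane waves, and rests on a spherical mean of the linearized cost which is of order at least $1/|\det|$. For the div-curl-product at unit vectors $e,h\in\R^3$ the corresponding cost is $(|e\times\xi|^2+(h\cdot\xi)^2)^{-1}$. Its mean over $|\xi|=1$ grows only logarithmically as $e\cdot h\to0$, so the non-integrable singularity exploited there is absent.

We use small isolated sources instead. If $E=\nabla u$, such a source forces a flux of $H$ along the level sets of $u$. In $\R^3$ these sets are surfaces, and carrying a flux far along a surface is expensive, because a disc has zero capacity relative to the whole plane. As in \cite{suragan}, we then add up the defects of a convex energy over widely separated scales and glue rescaled profiles together. We work with renormalized solutions in the spirit of DiPerna and Lions \cite{dl}, which lets us treat all exponents simultaneously. The proof of Theorem \ref{IV} uses the Lipschitz truncation method, see \cite{af}, and the pointwise description of Hardy--Sobolev functions, see \cite{hajlasz,ks}.

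\section{Definitions and Preliminaries}

All functions are real valued, $N\geq2$, and $B_r$ is the open ball of radius $r$ about the origin. For a ball $B$, the concentric ball with $t$ times its radius is $tB$. We usually omit the target of a function space. Differential equations hold in the sense of distributions.

An \emph{atom} in a ball $B$ is a function $b$ vanishing outside $B$ with $|b|\leq|B|^{-1}$ and $\int b=0$. The space $\Ha(\R^N)$ consists of the sums $\sum_i\lambda_ib_i$ with atoms $b_i$ and $\sum_i|\lambda_i|<\infty$. Its norm is the infimum of $\sum_i|\lambda_i|$ over all such representations, see \cite[Chapter III]{stein2}.

Let $\om\subset\R^N$ be open and $f\in L^1_{\rm loc}(\om)$. We call $(u,H)\in W^{1,1}_{\rm loc}(\om)\times L^1_{\rm loc}(\om;\R^N)$ a \emph{renormalized solution} for $f$ if
\begin{equation}
\label{ren}
\int_\om f\,G'(u)\,\eta=-\int_\om G(u)\,H\cdot\nabla\eta
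\end{equation}
for all Lipschitz functions $\eta$ with compact support in $\om$ and all $G\in C^1(\R)$ with $G$ and $G'$ bounded. The property is preserved if a constant is added to $u$, if $H$ and $f$ are multiplied by the same number, and under the rescaling
\begin{equation}
\label{scale}
(u,H,f)\mapsto\big(r^{-1}u(x_0+r\,\cdot),\,H(x_0+r\,\cdot),\,f(x_0+r\,\cdot)\big).
\end{equation}

\begin{lem}
\label{prodren}
Let $\om$ be a ball, $1<p<\infty$, and let $E\in L^p(\om)$ and $H\in L^{p'}(\om)$ satisfy $\curl E=0$ and $\dv H=0$. Then $E=\nabla u$ with $u\in W^{1,p}(\om)$, and \eqref{ren} holds with $f=E\cdot H$ for every $G\in C^1(\R)$ with bounded derivative.
\end{lem}

\begin{proof}
The potential exists by the Poincar\'e lemma. As $\eta G(u)\in W^{1,p}_0(\om)$, we have $\int H\cdot\nabla(\eta G(u))=0$.
\end{proof}

\begin{lem}
\label{pointwise}
A renormalized solution for $f$ satisfies $\nabla u\cdot H=f$ almost everywhere.
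\end{lem}

\begin{proof}
Let $x_0$ be a Lebesgue point of $\nabla u$, $H$ and $f$, with values $e$, $h$ and $f_0$. Apply \eqref{scale} and subtract from the first component its mean over $B_1$. By Poincar\'e's inequality the resulting triples converge in $L^1(B_1)$ to $(e\cdot x,h,f_0)$ as $r\to0$. Since $G$ and $G'$ are bounded and continuous, \eqref{ren} passes to the limit. Choosing $G(t)=t$ for $|t|\leq|e|+1$ we get $f_0\int\eta=-\int(e\cdot x)\,h\cdot\nabla\eta=(e\cdot h)\int\eta$.
\end{proof}

\begin{lem}
\label{compact}
Let $Q$ be an open cube, $1<s<\infty$, and let $f_k\to f$ weakly$^*$ in $L^\infty(Q)$. Let $(u_k,H_k)$ be renormalized solutions for $f_k$ with $(\nabla u_k,H_k)$ bounded in $L^s(Q)$. Then there is a renormalized solution $(u,H)$ for $f$ such that $(\nabla u_k,H_k)\wto(\nabla u,H)$ in $L^s(Q)$ along a subsequence.
\end{lem}

\begin{proof}
We may assume $\int_Qu_k=0$. By Rellich's selection theorem, a subsequence satisfies $u_k\wto u$ in $W^{1,s}(Q)$, $u_k\to u$ almost everywhere, and $H_k\wto H$ in $L^s(Q)$. Dominated convergence gives $G(u_k)\to G(u)$ in $L^{s'}(Q)$ and $G'(u_k)\to G'(u)$ in $L^1(Q)$. Hence \eqref{ren} passes to the limit.
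\end{proof}

\section{The div-curl-Product}
\label{secneg}

\subsection{An Isolated Source}

In this subsection and the next one, $N=3$. Put
$$\psi(t):=\min\{t^2,t\},\qquad t\geq0.$$
Constant fields $e,h$ with $e\cdot h=0$ solve our equation for $f=0$. The key lemma says that a unit source forces an arbitrarily large deviation from each of these solutions.

\begin{lem}[cost of an isolated source]
\label{cell}
For all $T,\Lambda\geq1$ there is $R=R(T,\Lambda)\geq4$ with the following property. Let $(u,H)$ be a renormalized solution for $f$ in a neighbourhood of $\overline{B_R}\subset\R^3$, where $f=\one_{B_1}$ or $f=-\one_{B_1}$ in $B_R$. Then for all $e,h\in\R^3$ with $|e|,|h|\leq T$ and $e\cdot h=0$
$$\int_{B_R}\psi\big(|(\nabla u,H)-(e,h)|\big)\geq\Lambda.$$
\end{lem}

\begin{proof}
After changing the signs of $H$ and $h$ we may assume $f=\one_{B_1}$ in $B_R$. Put $w:=|(\nabla u,H)-(e,h)|$ and suppose that $R\geq4$ and $\int_{B_R}\psi(w)<\Lambda$. We bound $R$ in terms of $T$ and $\Lambda$. All constants $C$ depend on $T$ and $\Lambda$ only. Treating $\{w\leq1\}$ and $\{w>1\}$ separately, we get for bounded $a\geq0$
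\begin{equation}
\label{split}
\int_{B_R}wa\leq\Lambda^{1/2}\|a\|_2+\Lambda\|a\|_\infty.
\end{equation}

\emph{Step 1: The values of $u$ on $B_1$.} By \eqref{split}, $\int_{B_2}(|\nabla u|+|H|)\leq C$. Normalize $\int_{B_1}u=0$. The inequalities of Poincar\'e and Chebyshev give $\tau=\tau(T,\Lambda)\geq1$ with
\begin{equation}
\label{tight}
|B_1\cap\{|u|\leq\tau\}|\geq\tfrac34|B_1|.
\end{equation}
For a bounded interval $I$ of positive length choose $G$ with $G'\geq\one_I$ and $|G|\leq|I|$. Then \eqref{ren}, with a cut-off function between $B_1$ and $B_2$, yields
\begin{equation}
\label{density}
|B_1\cap\{u\in I\}|\leq C|I|.
\end{equation}

\emph{Step 2: The vector $e$ is not small.} Let $4\leq\rho\leq R$ and suppose $|e|\leq\rho^{-3}$. Let $m$ be a median of $u$ on $B_\rho$, and let $v$ be one of the two functions $\min\{(u-m)^\pm,1\}$. It vanishes on at least half of $B_\rho$. We apply the scale invariant Sobolev--Poincar\'e inequality to $v^4$, and \eqref{split} to $a=v^3\one_{B_\rho}$. For $X:=\int_{B_\rho}v^6$ this gives
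$$X^{2/3}\leq C\int_{B_\rho}v^3(w+|e|)\leq C(X^{1/2}+1),$$
and hence $X\leq C$.

By \eqref{density} we can fix $\epsilon=\epsilon(T,\Lambda)\in(0,1)$ such that $|B_1\cap\{|u-m|\leq2\epsilon\}|\leq|B_1|/4$. The set $D:=B_\rho\cap\{|u-m|>\epsilon\}$ satisfies $|D|\leq C$ by the bound for $X$, and so $\int_D|H|\leq C$ by \eqref{split}. Choose a non-decreasing $G$ with
$$|G|\leq2\tau+2,\qquad G=0\text{ on }[m-\epsilon,m+\epsilon],\qquad G'=1\text{ on }[-\tau,\tau]\setminus[m-2\epsilon,m+2\epsilon].$$
Let $\eta=1$ on $B_{\rho/2}$, $\eta=0$ outside $B_\rho$, and $|\nabla\eta|\leq2/\rho$. Then \eqref{tight} and \eqref{ren} show
$$\tfrac12|B_1|\leq\int_{B_1}G'(u)\leq\frac{C}{\rho}\int_D|H|\leq\frac{C}{\rho}.$$
We now fix $\rho=\rho(T,\Lambda)\geq4$ so large that this is impossible. If $R<\rho$ we are done. Otherwise we have proved $|e|>\rho^{-3}$.

\emph{Step 3: Quadratic volume growth.} Put $S_t:=B_t\cap\{|u|<3\tau\}$ for $1\leq t\leq R$. The truncation of $u$ at $\pm3\tau$ has the gradient $\one_{\{|u|<3\tau\}}\nabla u$ and oscillates by at most $6\tau$. Integrating its derivative along the chords of $B_t$ parallel to $e$, we find
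$$\int_{S_t}\frac{e}{|e|}\cdot\nabla u\leq6\tau\pi t^2.$$
By \eqref{split} it follows that $|e|\,|S_t|\leq6\tau\pi t^2+\int_{B_t}w\leq Ct^2$. Thus Step 2 gives
\begin{equation}
\label{growth}
|S_t|\leq Ct^2,\qquad1\leq t\leq R.
\end{equation}

\emph{Step 4: A logarithmic cut-off.} Choose $G\in C^1(\R)$ with support in $(-3\tau,3\tau)$, $|G'|\leq1$, and $G(t)=t$ for $|t|\leq\tau$. By \eqref{tight}, $\int_{B_1}G'(u)\geq|B_1|/2$. Let
$$\eta(x):=\min\Big\{1,\frac{\log^+(R/|x|)}{\log R}\Big\},\qquad a:=\one_{S_R}|\nabla\eta|.$$
Then $\|a\|_\infty\leq1/\log R$. Summing \eqref{growth} over dyadic shells gives $\|a\|_2^2\leq C/\log R$.

It remains to remove the constant field $h$. Put $z:=|e|^{-2}h\times e$. Then $|z|\leq C$, and $e\times z=h$ because $e\cdot h=0$. Therefore $|H-\nabla u\times z|\leq Cw$. If $\widehat G$ is a primitive of $G$, then $G(u)\nabla u\times z=\nabla(\widehat G(u))\times z$, which is solenoidal. By \eqref{ren} and \eqref{split} we conclude
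$$\tfrac12|B_1|\leq-\int G(u)\,(H-\nabla u\times z)\cdot\nabla\eta\leq C\int_{B_R}wa\leq\frac{C}{\sqrt{\log R}}.$$
This bounds $R$, as required.
\end{proof}

\subsection{Sources on Many Scales}

Let $Q:=(0,1)^3$, $1<s\leq2$, and $\Phi_s(F):=(1+|F|^2)^{s/2}$ for $F\in\R^6$. For $f\in L^\infty(Q)$ define
$$\En_s(f):=\inf\Big\{\int_Q\Phi_s(\nabla u,H)\,:\,(u,H)\text{ is a renormalized solution for }f\text{ in }Q\Big\}\in[1,\infty].$$
By Lemma \ref{compact} and convexity, $\En_s$ is sequentially weakly$^*$ lower semicontinuous. For every $T\geq1$ there is $c_0=c_0(s,T)>0$ such that
\begin{equation}
\label{convex}
\Phi_s(F')-\Phi_s(F)-D\Phi_s(F)\cdot(F'-F)\geq c_0\,\psi(|F'-F|)\qquad\text{if }|F|\leq T.
\end{equation}
For $|F'-F|\leq1$ this holds because the Hessian of $\Phi_s$ is uniformly positive definite on bounded sets. It extends to $|F'-F|>1$ by convexity along rays starting at $F$.

\begin{theo}[unbounded energy for bounded data]
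\label{unbounded}
For every $1<s\leq2$
$$\sup\Big\{\En_s(f)\,:\,f\in C_c^\infty(Q),\ |f|\leq1,\ \int_Qf=0\Big\}=\infty.$$
\end{theo}

\begin{proof}
Suppose that the supremum is at most $M-1$. Call a measurable function \emph{admissible} if it has compact support in $Q$, mean zero, and modulus at most one. By mollification and lower semicontinuity, $\En_s(f)\leq M-1$ for all admissible $f$. Put $T:=4M$, take $c_0$ from \eqref{convex}, and set
$$\Lambda:=1+288M/c_0,\qquad R:=R(T,\Lambda),\qquad\theta:=(8R)^{-3}.$$

\emph{Step 1: One scale.} Let $f$ be admissible and vanish on an open set $Z\subset Q$ with $|Z|\geq1/2$. Let $\mathcal{Q}_k$ be the family of closed dyadic cubes of side $\ell=2^{-k}$ contained in $Z$. In the interior of each $P\in\mathcal{Q}_k$ place two disjoint closed balls of radius $\ell/8$. Let $B_P^+$ and $B_P^-$ be the concentric balls of radius $r:=\ell/(8R)$, and put
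$$g_k:=\sum_{P\in\mathcal{Q}_k}(\one_{B_P^+}-\one_{B_P^-}).$$
Then $f+g_k$ is admissible, $g_k\to0$ weakly$^*$, and the support of $g_k$ has measure at most $2|B_1|\theta\leq9\theta$. We claim that
\begin{equation}
\label{gain}
\liminf_{k\to\infty}\En_s(f+g_k)\geq\En_s(f)+\tfrac14c_0\Lambda\theta.
\end{equation}

Pass to a subsequence realizing the lower limit. Choose renormalized solutions for $f+g_k$ such that $F_k:=(\nabla u_k,H_k)$ satisfies $\int_Q\Phi_s(F_k)\leq\En_s(f+g_k)+1/k$. By Lemma \ref{compact} we may assume $F_k\wto F=(\nabla u,H)$ in $L^s(Q)$, where $(u,H)$ is a renormalized solution for $f$. Thus $\En_s(f)\leq\int_Q\Phi_s(F)\leq M$. By Lemma \ref{pointwise} and Chebyshev's inequality the set
$$Y:=\{x\in Z\,:\,|F(x)|\leq T,\ \nabla u(x)\cdot H(x)=0\}$$
has measure at least $1/4$. Since $D\Phi_s(F)\in L^{s'}(Q)$, we get from \eqref{convex} on $Y$ and from convexity on $Q\setminus Y$ that
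\begin{equation}
\label{defect}
\int_Q\Phi_s(F_k)\geq\En_s(f)+c_0\int_Y\psi(|F_k-F|)+o(1).
\end{equation}

Next we freeze $F$. Let $\mathcal{G}_k$ consist of those $P\in\mathcal{Q}_k$ with $|P\cap Y|\geq|P|/2$, and let $Y_k$ be their union. As $Z$ is open, the Lebesgue density theorem gives $|Y_k\triangle Y|\to0$. Let $\overline F_P$ be the mean of $F$ over $P$. For each $P\in\mathcal{G}_k$ there is a point of $P\cap Y$ at which the value $F_P$ of $F$ satisfies $|P|\,|F_P-\overline F_P|\leq2\int_P|F-\overline F_P|$. Hence
$$\sum_{P\in\mathcal{G}_k}\int_P|F-F_P|\leq3\sum_{P\in\mathcal{Q}_k}\int_P|F-\overline F_P|\to0.$$
Moreover, $\int_{Y_k\setminus Y}|F_k-F|\to0$ by H\"older's inequality, because $s>1$. Since $\psi$ is Lipschitz and $\psi(t)\leq t$, it follows that
$$\int_Y\psi(|F_k-F|)\geq\sum_{P\in\mathcal{G}_k}\int_P\psi(|F_k-F_P|)+o(1).$$
Each $F_P=(e,h)$ satisfies $|e|,|h|\leq T$ and $e\cdot h=0$. We rescale $B_P^+$ to $B_1$ by \eqref{scale} and apply Lemma \ref{cell}. It shows that the integral over $P$ is at least $\Lambda r^3=\Lambda\theta|P|$. So the sum is at least $\Lambda\theta|Y_k|$, and \eqref{defect} gives \eqref{gain}.

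\emph{Step 2: Iteration.} Let $J:=\lfloor1/(18\theta)\rfloor\geq1/(36\theta)$, $f_0:=0$ and $Z_0:=Q$. For $j=1,\dots,J$ apply Step 1 to $f_{j-1}$ and $Z_{j-1}$, and choose $k$ so large that $f_j:=f_{j-1}+g_k$ satisfies
$$\En_s(f_j)\geq\En_s(f_{j-1})+\tfrac18c_0\Lambda\theta.$$
Let $Z_j$ be $Z_{j-1}$ with the support of $g_k$ removed. This set is open, $f_j$ vanishes on it, and $|Z_j|\geq1-9j\theta\geq1/2$. So all $J$ steps can be carried out. At the end $\En_s(f_J)\geq c_0\Lambda/288>M$, although $f_J$ is admissible. This is a contradiction.
\end{proof}

\begin{theo}[no renormalized solution]
\label{main3d}
There is $f\in C_c(\R^3)$ with $\int f=0$, smooth away from the origin, which has no renormalized solution with $(\nabla u,H)\in L^s(U)$, for any $s>1$ and any open neighbourhood $U$ of the origin.
\end{theo}

\begin{proof}
For $j\geq1$ put $s_j:=1+1/j$, $\ell_j:=4^{-j}$ and $x_j:=(\ell_j,0,0)$. The cubes $Q_j:=x_j+\ell_jQ$ are disjoint and accumulate only at the origin. By Theorem \ref{unbounded} there are $\varphi_j\in C_c^\infty(Q)$ with $|\varphi_j|\leq1$, $\int\varphi_j=0$ and $\En_{s_j}(\varphi_j)\geq\ell_j^{-5}$. Then
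$$f(x):=\sum_{j\geq1}\ell_j\,\varphi_j\big((x-x_j)/\ell_j\big)$$
has compact support, mean zero and the stated regularity. Let $(u,H)$ be a solution as in the statement. We may assume that $U$ is bounded and $s\leq2$. For large $j$ we have $Q_j\subset U$ and $s_j\leq s$. The pair $\big(\ell_j^{-1}u(x_j+\ell_j\,\cdot),\,\ell_j^{-1}H(x_j+\ell_j\,\cdot)\big)$ is a renormalized solution for $\varphi_j$, and so
$$\ell_j^{-5}\leq\ell_j^{-3}\int_{Q_j}\Phi_{s_j}(\nabla u,\ell_j^{-1}H)\leq\ell_j^{-5}\int_{Q_j}\Phi_s(\nabla u,H).$$
The last integral tends to zero, a contradiction.
\end{proof}

Theorem \ref{II} follows from Theorem \ref{main3d} and Lemma \ref{prodren}, with $s=\min\{p,p'\}$.

\subsection{Higher Dimensions}

A small divisor argument of classical type shows that Theorem \ref{II} has no analogue for $N\geq4$, and that its function cannot be H\"older continuous.

\begin{lem}
\label{sharp}
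Let $f\in L^2(\R^N/\Z^N)$. Suppose that $N\geq4$, or that $N=3$ and $\sum_m|\hat f(m)|^2\log(2+|m|)<\infty$. Then for almost every unit vector $e$ there is $H\in L^2(\R^N/\Z^N)$ with $\dv H=0$ and $e\cdot H=f$.
\end{lem}

\begin{proof}
For $m\in\Z^N\setminus\{0\}$ let $\pi_m$ be the orthogonal projection onto $m^\perp$. Almost every $e$ satisfies $\pi_me\neq0$ for all $m$. Put $\hat H(0):=\hat f(0)e$ and $\hat H(m):=\hat f(m)|\pi_me|^{-2}\pi_me$. Then $m\cdot\hat H(m)=0$ and $e\cdot\hat H(m)=\hat f(m)$. It remains to show that $\sum_{m\neq0}|\hat f(m)|^2|\pi_me|^{-2}<\infty$ for almost every $e$.

The integral of $|\pi_me|^{-2}$ over the sphere is $c_N\int_0^\pi\sin^{N-4}t\,dt$, which settles the case $N\geq4$. For $N=3$ the sets $\{e:|\pi_me|<|m|^{-2}\}$ have measure $O(|m|^{-4})$, so almost every $e$ lies in only finitely many of them. The integral of $|\pi_me|^{-2}$ over the complement of such a set is $O(\log(2+|m|))$, and the claim follows.
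\end{proof}

The local statements made after Theorem \ref{II} follow by cutting off and periodizing, since a H\"older continuous periodic function has a fractional derivative in $L^2$.

\begin{proof}[Proof of Theorem \ref{III}]
Normalize both norms to one, write $E=\nabla u$ as in Lemma \ref{prodren}, and put $f:=E\cdot H\geq0$. For $\tau>0$ choose $G_\tau\in C^1(\R)$ with $0\leq G_\tau'\leq1$, $|G_\tau|\leq2\tau$, and $G_\tau(t)=t$ for $|t|\leq\tau$. For $\rho\leq1/4$, we use \eqref{ren} with a cut-off function between $B_\rho$ and $B_{2\rho}$ and obtain
\begin{equation}
\label{low}
\int_{B_\rho}fG_\tau'(u)\leq\frac{2\tau}{\rho}\int_{B_{2\rho}}|H|\leq c\,\tau\rho^{N/p-1}.
\end{equation}

If $p>N$, normalize $u(0)=0$. By Morrey's inequality $|u|\leq\tau:=cr^{1-N/p}$ on $B_r$, and \eqref{low} with $\rho=1/4$ gives the estimate.

If $p<N$, normalize $\int_{B_1}u=0$ and put $\kappa:=p/(N-p)$. Then $\||u|^{1+\kappa}\|_p\leq c$ by Sobolev's inequality. The function $G(t):=t-G_\tau(t)$ is non-decreasing and satisfies $|G(t)|\leq\tau^{-\kappa}|t|^{1+\kappa}$. Lemma \ref{prodren} therefore gives
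$$\int_{B_{1/4}}f\big(1-G_\tau'(u)\big)\leq c\,\tau^{-\kappa}.$$
Adding \eqref{low} with $\rho=r$ we get $\int_{B_r}f\leq c(\tau r^{N/p-1}+\tau^{-\kappa})$. For $\tau=r^{-(N-p)^2/(Np)}$ both terms equal $r^{1-p/N}$.

For the last assertion let $\beta_0$ be the indicator function of $B_2\setminus B_1$, and let $\beta_j$, $j\geq1$, be that of $B_{2^{-j}}$, all normalized to have integral one. Each $\beta_j-\beta_{j-1}$ is a uniformly bounded multiple of an atom, so $\|\beta_j-\beta_0\|_{\Ha}\leq cj$. Hence
$$f:=\sum_{j\geq1}j^{-3}(\beta_j-\beta_0)\in\Ha(\R^N).$$
This function is non-negative in $B_1$, and its integral over $B_{2^{-j}}$ is at least $j^{-3}$. By the estimate just proved, it is not a div-curl-product in $B_1$ for any $p\neq N$.
\end{proof}

\section{Generalizations}

Let $\A_0$, $\A_1$ be a first order complex as in the introduction, and assume that a regular vector exists. Fix $1<p<\infty$ and put $r:=2p'$. Unless stated otherwise, constants depend only on the complex and on $p$.

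\subsection{Real Analysis Toolbox}

We write $L^t_0(D)$ for the functions in $L^t(D)$ with mean zero, extended by zero outside $D$, and $\mathcal{M}$ for the Hardy--Littlewood maximal operator. We use two known results.
\begin{itemize}
\item Bogovskii's theorem, see \cite[Section III.3]{galdi}. If $D$ is a ball or a simplex, $1<t<\infty$ and $g\in L^t_0(D)$, then $g=\dv w$ for some $w\in W_0^{1,t}(D)$ with $\|\nabla w\|_t\leq c\|g\|_t$. The constant depends only on $t$ and the shape of $D$. If $g\in C_c^\infty(D)$, one can take $w\in C_c^\infty(D)$.
\item For smooth $w$ on $\R^N$ and all $x,y$, see \cite{hajlasz},
\begin{equation}
\label{haj}
|w(x)-w(y)|\leq c|x-y|\big(\mathcal{M}|\nabla w|(x)+\mathcal{M}|\nabla w|(y)\big).
\end{equation}
\end{itemize}

\begin{lem}[decomposition by height]
\label{decomp}
Let $f=\sum_i\lambda_ib_i\neq0$ be a finite sum with atoms $b_i\in C_c^\infty(B_i)$, and let $K\geq2$. Then there are integers $j_0\leq j_1$, non-empty open sets $\om_{j_1}\subset\dots\subset\om_{j_0}\subset\bigcup_i2B_i$, and Lipschitz vector fields $X_j$ vanishing outside $\om_j$, such that
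$$f=\sum_{j=j_0}^{j_1}\dv X_j,\qquad\Lip X_j\leq4K^{j+1},\qquad\sum_{j=j_0}^{j_1}K^j|\om_j|\leq c\sum_i|\lambda_i|.$$
\end{lem}

\begin{proof}
Write $b_i=\dv w_i$ with $w_i\in C_c^\infty(B_i)$ and $\|\nabla w_i\|_2\leq c|B_i|^{-1/2}$. Outside $2B_i$ we have $\mathcal{M}|\nabla w_i|\leq c|B_i|^{-1}$. Therefore, by \eqref{haj}, the functions
$$W:=\sum_i\lambda_iw_i,\qquad g:=c\sum_i|\lambda_i|\big(\mathcal{M}|\nabla w_i|+|B_i|^{-1}\big)\one_{2B_i}$$
satisfy $|W(x)-W(y)|\leq|x-y|(g(x)+g(y))$ for all $x,y$, if $c$ is large enough. The maximal theorem in $L^2$ gives $\|g\|_1\leq c\sum_i|\lambda_i|$.

The function $g$ is lower semicontinuous and bounded, and it has a positive lower bound on $\{g>0\}$. Put $\om_j:=\{g>K^j\}$. Choose $j_0$ with $\om_{j_0}=\{g>0\}$, and let $j_1$ be the largest index with $\om_{j_1}\neq\emptyset$. Then $\sum_jK^j|\om_j|\leq2\|g\|_1$. By Kirszbraun's theorem, the restriction of $W$ to $\R^N\setminus\om_j$ has an extension $W_j$ with $\Lip W_j\leq2K^j$. We can take $W_{j_0}=0$, and $W_{j_1+1}=W$. Now put $X_j:=W_{j+1}-W_j$.
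\end{proof}

Next we triangulate a non-empty bounded open set $\om\subset\R^N$. Take its Whitney decomposition into closed dyadic cubes, see \cite[Chapter VI]{stein1}. The size of each cube is comparable to its distance from $\partial\om$, and the sides of touching cubes differ by a factor of at most $4$.

For $x\in\om$, take from every cube containing $x$ the relatively open face which contains $x$, the interior counting as a face. The intersection of these faces is a relatively open box, the cell of $x$. The cubes containing $x$ cover a neighbourhood of each point of this cell, so no other cube meets it. Hence the cells form a partition of $\om$, and the closure of a cell is a union of cells. In order of increasing dimension, we cone each cell from its centre over the triangulation of its boundary. The result is a locally finite triangulation of $\om$.

For a vertex $v$ let $\varphi_v$ be its piecewise affine hat function, $\omega_v:=\{\varphi_v>0\}$ its open star, and $h_v$ the smallest side length of a cube containing $v$. The vertices $v'$ of the simplices at $v$ lie in $\frac18h_v\Z^N$, within distance $ch_v$ of $v$. The ratios $h_{v'}/h_v$ are powers of two between $1/4$ and $4$. This gives the following properties.
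\begin{itemize}
\item[\bf(T1)] Up to translation and dilation by $h_v^{-1}$, the triangulated star $\omega_v$ and the ratios $h_{v'}/h_v$ belong to a finite list depending only on $N$.
\item[\bf(T2)] On $\omega_v$ we have $c^{-1}h_v\leq\dist(\cdot,\partial\om)\leq ch_v$ and $|\nabla\varphi_v|\leq c/h_v$. Moreover, $\sum_v\varphi_v=1$ in $\om$, and each point lies in at most $N+1$ stars.
\end{itemize}

\begin{lem}[a regular field]
\label{field}
There is a Lipschitz map $a_\om:\R^N\to V_0$ with $\Lip a_\om\leq c$ which vanishes outside $\om$, such that $E_\om:=\A_0a_\om$ is constant on each simplex. Its values on the simplices belong to a finite set of regular vectors. Neither this set nor $c$ depends on $\om$.
\end{lem}

\begin{proof}
By (T1) there is a colouring $\chi$ of the vertices by $L=L(N)$ colours in which neighbours have different colours. For $z\in V_0^L$ put
$$a_\om:=\sum_vh_v\,z_{\chi(v)}\,\varphi_v\quad\text{in }\om,\qquad a_\om:=0\quad\text{outside }\om.$$
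By (T2) we have $|\nabla a_\om|\leq c|z|$ and $|a_\om|\leq c|z|\dist(\cdot,\partial\om)$ in $\om$. Hence $\Lip a_\om\leq c|z|$.

On an $N$-simplex $S$, the value $e_S(z)$ of $\A_0a_\om$ is a linear function of $z$. The vertices of $S$ have different colours, so every gradient of $a_\om|_S$ occurs for some $z$. Thus $e_S:V_0^L\to V$ is onto. By (T1) only finitely many maps $e_S$ occur, as $\om$, $\chi$ and $S$ vary.

A vector $e\in V$ is regular exactly if the Gram determinant $\Gamma(e):=\det(\scp{A_1^ie}{A_1^je})_{i,j}$ is not zero. By assumption the polynomial $\Gamma$ does not vanish identically on $V$, and so none of the finitely many polynomials $\Gamma\circ e_S$ vanishes identically. We fix once and for all a point $z$ at which their product is not zero.
\end{proof}

\begin{lem}[solvability on a star]
\label{star}
There are $\epsilon_0,c>0$, independent of $\om$ and $v$, with the following property. Let $E'\in L^\infty(\R^N;V_1)$ satisfy $\A_1E'=0$ and $\|E'\|_\infty\leq\epsilon_0$. Then for every $g\in L^r_0(\omega_v)$ there is $\gamma\in W^{1,r}_0(\omega_v;V_2)$ with
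$$\scp{E_\om+E'}{\A_1^*\gamma}=g,\qquad\|\nabla\gamma\|_r\leq c\|g\|_r.$$
\end{lem}

\begin{proof}
For every bounded $E$ with $\A_1E=0$, the operator $\mathcal{L}_E\gamma:=\scp{E}{\A_1^*\gamma}$ maps $W_0^{1,r}(\omega_v;V_2)$ into $L^r_0(\omega_v)$, and $\|\mathcal{L}_E\gamma\|_r\leq c\|E\|_\infty\|\nabla\gamma\|_r$. We first show that $\mathcal{L}:=\mathcal{L}_{E_\om}$ is onto.

On an $N$-simplex $S$ of the star, with $E_\om=e$ on $S$, we have
$$\mathcal{L}\gamma=\dv(M_e\gamma),\qquad(M_e\gamma)_i:=-\scp{A_1^ie}{\gamma}.$$
Since $e$ is regular, $M_e:V_2\to\R^N$ has a right inverse. By Bogovskii's theorem the range of $\mathcal{L}$ contains $L^r_0(S)$.

Let $S$ and $S'$ share a facet $\sigma$ containing $v$, and let $\nu$ be its unit normal pointing out of $S$. Take $\gamma:=\zeta A_1(\nu)e$, where $\zeta\geq0$ is a test function which is positive at the centre of $\sigma$ and supported close to it. Then $\mathcal{L}\gamma$ is supported in $S\cup S'$, has mean zero, and satisfies
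$$\int_S\mathcal{L}\gamma=-|A_1(\nu)e|^2\int_\sigma\zeta\neq0.$$
Any two $N$-simplices of the star are joined by a chain of such pairs, because the $(N-2)$-skeleton does not disconnect a small ball about $v$. So a linear combination of these functions $\mathcal{L}\gamma$ has the same integral as $g$ over each simplex. The remainder lies in $\sum_SL^r_0(S)$. Thus $\mathcal{L}$ is onto.

The open mapping theorem gives a solution with $\|\nabla\gamma\|_r\leq c\|g\|_r$. The constant is invariant under translation and dilation, so it is uniform by (T1) and Lemma \ref{field}. For small $\epsilon_0$ the operator $\mathcal{L}_{E'}$ has norm at most $1/(2c)$. Successive approximation then solves $(\mathcal{L}+\mathcal{L}_{E'})\gamma=g$ with the constant $2c$.
\end{proof}

\begin{lem}[solvability on an open set]
\label{step}
Let $E'$ be as in Lemma \ref{star}. Let $X$ be a Lipschitz vector field vanishing outside $\om$, and let $H'\in L^r(\R^N;V_1)$ satisfy $\A_0^*H'=0$. Then there is $\widetilde H\in L^r(\R^N;V_1)$, vanishing outside $\om$, with $\A_0^*\widetilde H=0$ and
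$$\scp{E_\om+E'}{\widetilde H}=\dv X-\scp{E_\om}{H'},\qquad\|\widetilde H\|_r^r\leq c\big((\Lip X)^r|\om|+\|H'\|_r^r\big).$$
The constant does not depend on $\om$.
\end{lem}

\begin{proof}
The right-hand side of the equation vanishes almost everywhere outside $\om$. In $\om$ it is the locally finite sum of the functions
$$g_v:=\dv(\varphi_vX)-\scp{\A_0(\varphi_va_\om)}{H'}.$$
As $\A_0^*H'=0$, we have $g_v\in L^r_0(\omega_v)$. By (T2), $|X|\leq ch_v\Lip X$ and $|a_\om|\leq ch_v$ on $\omega_v$, and hence $|g_v|\leq c(\Lip X+|H'|)$. Let $\gamma_v$ be the solution for $g_v$ given by Lemma \ref{star}, and put $\widetilde H:=\sum_v\A_1^*\gamma_v$. The stars have bounded overlap, so the series converges in $L^r$ and satisfies the estimate. Finally, $\A_0^*\A_1^*=0$ gives $\A_0^*\widetilde H=0$.
\end{proof}

\subsection{The Converse $\A_0^*$-$\A_1$-Lemma}

The following statement contains Theorem \ref{IV}.

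\begin{theo}[converse $\A_0^*$-$\A_1$-lemma]
\label{converse}
Let $f=\sum_i\lambda_ib_i$ with atoms $b_i$ in balls $B_i$ and $\lambda:=\sum_i|\lambda_i|<\infty$. Then there are $a\in W^{1,p}_{\rm loc}(\R^N;V_0)$ and $H\in L^{p'}(\R^N;V_1)$ such that, with $E:=\A_0a$,
\begin{itemize}
\item $\A_1E=0$, $\A_0^*H=0$ and $\scp{E}{H}=f$,
\item $\|\nabla a\|_p^p+\|H\|_{p'}^{p'}\leq c\lambda$,
\item $E$ and $H$ vanish almost everywhere outside $\bigcup_i4B_i$.
\end{itemize}
\end{theo}

\begin{proof}
\emph{Step 1: Construction for finite sums of smooth atoms.} Let $f$ be as in Lemma \ref{decomp}, and apply that lemma with a number $K\geq2$ to be fixed below. For $j_0-1\leq j\leq j_1$ put
$$a_j:=\sum_{i=j_0}^jK^{i/p}a_{\om_i},\qquad E_j:=\A_0a_j,$$
where the empty sum is zero. If $K$ is large, then $\|K^{-j/p}E_{j-1}\|_\infty\leq c/(K^{1/p}-1)\leq\epsilon_0$.

Start with $H_{j_0-1}:=0$. For $j=j_0,\dots,j_1$ apply Lemma \ref{step} with
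$$\om=\om_j,\qquad E'=K^{-j/p}E_{j-1},\qquad X=K^{-j/p}X_j,\qquad H'=H_{j-1},$$
and put $H_j:=H_{j-1}+\widetilde H$. Then $\A_0^*H_j=0$. Multiplied by $K^{j/p}$, the equation of that lemma reads
$$\scp{E_j}{H_j-H_{j-1}}=\dv X_j-\scp{E_j-E_{j-1}}{H_{j-1}},$$
that is, $\scp{E_j}{H_j}=\scp{E_{j-1}}{H_{j-1}}+\dv X_j$. Hence $a:=a_{j_1}$ and $H:=H_{j_1}$ satisfy $\scp{\A_0a}{H}=f$.

\emph{Step 2: Estimates.} Since $r(1-1/p)=2$, Lemma \ref{step} gives
$$\|H_j\|_r^r\leq c_1\|H_{j-1}\|_r^r+c_1K^{r+2j}|\om_j|$$
with $c_1$ independent of $K$. We now fix $K$ so large that also $K\geq2c_1$. The numbers $y_j:=K^{-j}\|H_j\|_r^r$ then satisfy $y_j\leq\frac12y_{j-1}+cK^j|\om_j|$, and so $\sum_jy_j\leq c\lambda$.

Let $D_j:=\om_j\setminus\om_{j+1}$, with $\om_{j_1+1}:=\emptyset$. Almost everywhere on $D_j$ we have $H=H_j$ and $|\nabla a|=|\nabla a_j|\leq cK^{j/p}$. Outside $\om_{j_0}\subset\bigcup_i2B_i$ both fields vanish almost everywhere. Thus $\|\nabla a\|_p^p\leq c\sum_jK^j|\om_j|\leq c\lambda$. Two applications of the Cauchy--Schwarz inequality give
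$$\|H\|_{p'}^{p'}=\sum_j\int_{D_j}|H_j|^{r/2}\leq\sum_j\big(K^j|\om_j|\big)^{1/2}y_j^{1/2}\leq c\lambda.$$

\emph{Step 3: General $f$.} Truncating the series and mollifying, we find $f^k\to f$ in $L^1$, where $f^k$ is a finite combination of atoms in $C_c^\infty(2B_i)$ with coefficient sum at most $2^N\lambda$. Let $a^k,H^k$ be the corresponding fields, and subtract from $a^k$ its mean over the unit ball. By Rellich's selection theorem, along a subsequence $a^k\to a$ in $L^p_{\rm loc}$, $\nabla a^k\wto\nabla a$ in $L^p$, and $H^k\wto H$ in $L^{p'}$. The differential constraints, the estimate and the support condition pass to the limit. For every test function $\eta$, the equations $\A_0^*H^k=\A_0^*H=0$ yield
$$\int\eta f^k=-\int\scp{A_0(\nabla\eta)a^k}{H^k}\to-\int\scp{A_0(\nabla\eta)a}{H}=\int\eta\scp{\A_0a}{H}.$$
Hence $\scp{E}{H}=f$.
\end{proof}

\begin{rem}
\label{boundary}
Let $\om$ be any domain, and let $f$ be bounded, with compact support in $\om$ and mean zero. A partition of unity and finitely many chains of small balls write $f$ as a finite combination of atoms with $4B_i\subset\om$. The fields of Theorem \ref{converse} then vanish outside $\om$ and satisfy $\A_1E=0$ and $\A_0^*H=0$ in all of $\R^N$. So both satisfy their homogeneous boundary conditions on the whole of $\partial\om$ in the weak sense, and in particular all homogeneous mixed ones.
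\end{rem}

\section{Applications}
\label{secapp}

\subsection{The div-curl-Product Revisited}

Theorem \ref{II} is local. Therefore, in contrast with Remark \ref{boundary}, no choice of domain or boundary conditions gives a converse of the three-dimensional div-curl-lemma.

\begin{cor}
Let $\om\subset\R^3$ be open and non-empty. There is $f\in C_c(\om)$ with $\int f=0$ such that:
\begin{itemize}
\item[\bf(i)] $f$ is not the product of an irrotational field in $L^p_{\rm loc}(\om)$ and a solenoidal field in $L^{p'}_{\rm loc}(\om)$, for any $1<p<\infty$.
\item[\bf(ii)] $f$ is not the Jacobian of a map $v\in W^{1,p}_{\rm loc}(\om;\R^3)$ with $\cof\nabla v\in L^{p'}_{\rm loc}(\om)$, for any $2\leq p<\infty$.
\end{itemize}
\end{cor}

\begin{proof}
For (i), translate and dilate the function of Theorem \ref{II}. For (ii), write $\det\nabla v=\nabla v_1\cdot(\nabla v_2\times\nabla v_3)$. The second factor is a row of $\cof\nabla v$, and it is solenoidal since $p\geq2$.
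\end{proof}

For $p=3$ the condition on the cofactor is automatic, and (ii) recovers the three-dimensional non-solvability result of \cite{suragan}.

\subsection{Generalized Electro-Magnetics}

We take $V_0=\Lambda^{q-1}$, $V_1=\Lambda^q$, $V_2=\Lambda^{q+1}$, and the exterior derivative for $\A_0$ and $\A_1$. Then $\A_0^*=\pm\delta$, $V=\Lambda^q$ and $A_1(\xi)e=\xi\wedge e$.

The inclusion $\mathcal{P}_{q,p}\subset\Ha$ follows from Theorem \ref{I}. Indeed, by the boundedness of the Riesz transforms a closed form $E\in L^p(\R^N;\Lambda^q)$ equals $\ed a$ with $\nabla a\in L^p$. Then $\scp{\ed a}{H}$ is a finite sum of div-curl-products, one for each component of $a$. The identity $\mathcal{P}_{q,p}=\mathcal{P}_{N-q,p'}$ comes from the substitution $(E,H)\mapsto(*H,*E)$.

\begin{proof}[Proof of Theorem \ref{V}]
(i) By the last identity we may assume $2\leq q\leq N/2$. Put
$$e:=e'+e'',\qquad e':=\ed x^1\wedge\dots\wedge\ed x^q,\qquad e'':=\ed x^{q+1}\wedge\dots\wedge\ed x^{2q}.$$
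Each basis form occurring in $\xi\wedge e'$ has $q\geq2$ indices in $\{1,\dots,q\}$, and each one occurring in $\xi\wedge e''$ has at most one. So $\xi\wedge e=0$ implies $\xi\wedge e'=0$ and $\xi\wedge e''=0$, and hence $\xi=0$. Thus $e$ is regular, and Theorem \ref{IV} applies.

(ii) For $p\neq N$ use Theorem \ref{III}, and for $p=N=3$ use Theorem \ref{II}. For $p=N=2$ we can write $E=\nabla v_1$ and $H=(\partial_2v_2,-\partial_1v_2)$ with $v\in W^{1,2}_{\rm loc}(\R^2;\R^2)$. Then $E\cdot H=\det\nabla v$, and the theorem of Suragan quoted in the introduction applies.
\end{proof}

\begin{rem}
For $N=4$ and $q=2$, Theorem \ref{V} says that every $f\in\Ha(\R\times\R^3)$ has the form $f=E\cdot D-H\cdot B$, where $E,B,D,H\in L^2(\R\times\R^3;\R^3)$ solve Maxwell's equations
$$\partial_tB+\curl E=0,\qquad\dv B=0,\qquad\partial_tD-\curl H=0,\qquad\dv D=0,$$
and no material law is imposed.
\end{rem}

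\subsection{The Biharmonic Complex}

The converse can also hold in three dimensions. Let $\mathbb{S}$ and $\mathbb{T}$ be the symmetric and the trace-free $3\times3$ matrices, and let $\Rot$ and $\Div$ be the row-wise curl and divergence. The pair $\A_0=\Rot$, $\A_1=\Div$ with $V_0=\mathbb{S}$, $V_1=\mathbb{T}$, $V_2=\R^3$ is the first order part of the biharmonic complex, and $\A_0^*=\sym\Rot$. The corresponding div-curl-lemma is proved in \cite[Section 5.3]{pauly}.

\begin{theo}[converse $\sym\Rot$-$\Div$-lemma]
Let $1<p<\infty$. For every $f\in\Ha(\R^3)$ there are $E\in L^p(\R^3;\mathbb{T})$ and $H\in L^{p'}(\R^3;\mathbb{T})$ with
$$\Div E=0,\qquad\sym\Rot H=0,\qquad E:H=f,\qquad\|E\|_p\|H\|_{p'}\leq c\|f\|_{\Ha}.$$
\end{theo}

\begin{proof}
Let $[\xi]$ be the skew-symmetric matrix with $[\xi]x=\xi\times x$. Then $A_0(\xi)S=-S[\xi]$ for $S\in\mathbb{S}$. If $X\in\mathbb{T}$ is orthogonal to all these matrices, then $X[\xi]$ is skew-symmetric, that is, $X[\xi]=[\xi]X^\top$ for all $\xi$. Applying both sides to $\xi$ gives $\xi\times X^\top\xi=0$. So $X$ is a multiple of the identity, and hence $X=0$. This shows $V=\mathbb{T}$. As $A_1(\xi)e=e\xi$, the invertible matrix $e=\operatorname{diag}(1,1,-2)$ is regular, and Theorem \ref{IV} applies.
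\end{proof}

\end{document}
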